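\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem*{bthm}{Theorem}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{ex}[thm]{Example}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\newcommand{\zp}{\mathbb{Z}_p}
\newcommand{\qp}{\mathbb{Q}_p}
\newcommand{\fp}{\mathbb{F}_p}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\G}{\mathcal{G}}
\newcommand{\g}{\mathfrak{g}}
\newcommand{\Sl}{\mathfrak{sl}_2}
\newcommand{\rk}{\operatorname{rk}}
\newcommand{\ord}{\operatorname{ord}}
\newcommand{\gr}{\operatorname{gr}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\mat}[4]{\left(\begin{smallmatrix}#1&#2\\#3&#4\end{smallmatrix}\right)}

\begin{document}
\title[Coinvariants of Iwasawa modules]{Optimal exponents for the growth of coinvariants of Iwasawa modules over $SL_2$}
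\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

Throughout, $p$ denotes an odd prime. Let $M$ be a finitely generated module over the Iwasawa algebra $\fp[[\G]]$ of a compact $p$-adic Lie group $\G$. By a theorem of Harris \cite{harris}, the coinvariants $M_U$ under the principal congruence subgroup $U$ of level $p^n$ satisfy
\[\dim M_U=\rk(M)\,[\G:U]+O\big([\G:U]\,p^{-n}\big).\]
This estimate underlies the bounds of Calegari and Emerton \cite{ce1} for multiplicities of automorphic forms, and those of \cite{blls} for Betti numbers in $p$-adic analytic towers.

Many applications need subgroups which are not normal, such as $\Gamma_0(p^n)$. For these the true error term has been unknown even for $SL_2(\zp)$. The basic case is the group $T_n$ of matrices which are trivial modulo $p$ and diagonal modulo $p^n$. For a torsion module the trivial bound for $\dim M_{T_n}$ is $p^{2n}$, and one cannot expect less than $p^n$. Marshall \cite[Prop.~5]{marshall} obtained a bound of size roughly $p^{4n/3}$. Hu \cite[Thm.~1.2]{hu} reached $np^n$, but only when the action on $M$ extends to $GL_2(\qp)$. His proof uses the mod $p$ representation theory of that group, which is available neither for general modules nor over extensions of $\qp$. We close this gap, and we go on to find the optimal exponent for \emph{all} open subgroups of $SL_2(\zp)$.

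Let $\cO$ be a finite product of rings of integers of finite extensions of $\qp$. Let $T\subseteq PGL_2(\cO)$ be the diagonal torus and $K_n$ the principal congruence subgroup of level $p^n$.

\begin{bthm}[Theorem \ref{torus}]
Let $\G\subseteq PGL_2(\cO)$ be open and let $M$ be a finitely generated $\fp[[\G]]$-module. For all $n\geq1$ and all open subgroups $U\subseteq\G\cap TK_n$,
\[\dim M_U=\rk(M)\,[\G:U]+O\big(n\,[\G:U]\,p^{-n}\big).\]
\end{bthm}

The higher homology groups are bounded by the same error term. Apart from the factor $n$, the estimate is sharp for every module of codimension one.

\begin{bthm}[Theorem \ref{all}]
Let $\G\subseteq PGL_2(\zp)$ be open and let $M$ be a finitely generated $\fp[[\G]]$-module. For every open subgroup $U\subseteq\G$, of level $p^n$ say,
\[\dim M_U=\rk(M)\,[\G:U]+O\big(n\,[\G:U]\,p^{-n/2}\big).\]
For the $\zp$-ranks of the coinvariants of a $\zp[[\G]]$-module the same holds without the factor $n$. The exponent $1/2$ is best possible.
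\end{bthm}

In fact we determine the worst possible error for each individual $U\subseteq K_1$, up to a factor $O(n^3)$. It is attained by a permutation module $\fp[[K_1/\langle g\rangle]]$ with $g\in K_1\setminus K_2$. For permutation modules the problem amounts to counting orbits, and for such counts there are power savings in great generality due to Finis and Lapid \cite{fl}.

The proofs have two new ingredients. The first works for any uniform group (Theorem \ref{weights}). Up to a factor $O(n)$, the dimension of the \emph{mod $p$} coinvariants of $\fp[[G]]/\fp[[G]]f$ is a sum of non-negative contributions of the \emph{characteristic zero} representations of $G$. We obtain this by evaluating a suitable lift of $f$ at these representations. The second ingredient is that the multiplicity of such a module is a superharmonic function on the Bruhat--Tits tree (Theorem \ref{super}). This comes down to B\'ezout's theorem for a Hermitian curve.

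We give two applications, in which $b_1$ denotes the first Betti number.

\begin{bthm}[Corollaries \ref{hyp} and \ref{bianchi}]\mbox{}
\begin{enumerate}
\item Let $Y$ be an orientable hyperbolic $3$-manifold of finite volume, arithmetic or not, and let $Y_0(p^n)$ be its coverings of type $\Gamma_0(p^n)$ at a prime of degree one. Then $b_1(Y_0(p^n);\mathbb Q)\ll p^{n/2}$. If $Y$ has a cusp, this is the exact order of growth for almost all such primes.
\item For the subgroups of type $\Gamma_0(p^n)$ of a Bianchi group, of index $V_n$ say, there is a constant $\beta\geq 0$ such that
\[V_n^{3/4}\ll b_1(\Gamma_0(p^n);\fp)=\beta V_n+O(V_n^{3/4}\log V_n).\]
Here $p$ may be split, inert or ramified.
\end{enumerate}
\end{bthm}

Marshall and Hu applied their estimates to automorphic forms of growing weight. Those applications have since been superseded by Fu \cite{fu}, whose method concerns algebraic representations in characteristic zero, and we add nothing to them. We do not know whether the factor $n$ above is needed.

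\medskip
\textsc{Notation and conventions}
\begin{enumerate}
\item We write $\Omega(G)=\fp[[G]]$ and $\Lambda(G)=\zp[[G]]$, and $I_G\subseteq\Omega(G)$ for the augmentation ideal. Modules are left modules, and $\langle g\rangle$ is the closed subgroup generated by $g$. Larger finite coefficient fields are covered by restriction of scalars.
\item The rank of a module over $\Omega(\G)$ or $\Lambda(\G)$ is its rank over the algebra of a uniform open subgroup $V$, divided by $[\G:V]$.
\item For $n\geq1$ we put $K_n=\ker(SL_2(\cO)\to SL_2(\cO/p^n))=\exp(p^n\Sl(\cO))$. As $p$ is odd, we may identify $K_n$ with the corresponding kernel in $PGL_2(\cO)$. An open subgroup $U$ has \emph{level} $p^n$ if $n\geq 1$ is minimal with $K_n\subseteq U$.
\item Implied constants may depend on $p$, $\cO$, $\G$ and the module or space at hand, but never on $U$ or $n$.
\end{enumerate}

\section{Uniform groups and multiplicities}\label{uniform}

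We recall some results of Lazard, for which we refer to \cite[Ch.~4, 7, 9]{ddms}. Let $G$ be a uniform pro-$p$ group of dimension $d$ with Lie lattice $\g$. The map $\exp:\g\to G$ is a homeomorphism which preserves Haar measure. The subgroup $G_n=\exp(p^n\g)$ is uniform and normal, and it consists of the $p^n$th powers. Let $g_1,\dots,g_d$ generate $G$ and put $b_i=g_i-1$. Then $I_G^t$ is topologically spanned by the monomials $b^\alpha=b_1^{\alpha_1}\cdots b_d^{\alpha_d}$ with $|\alpha|\geq t$. For the $I_G$-adic filtration,
\[\gr\Omega(G)=\operatorname{Sym}(\g/p\g),\]
where $\exp(x)-1$ has symbol $x$. The rings $\Omega(G)$ and $\Lambda(G)$ are Noetherian local domains.

Fix $0\neq f\in\Omega(G)$, and let $\ord f$ be the largest $t$ with $f\in I_G^t$. For $U\subseteq G$ open put
\[M_f=\Omega(G)/\Omega(G)f,\qquad \kappa_f(U)=\dim (M_f)_U .\]
Thus $\kappa_f(U)$ is the dimension of the cokernel of right multiplication by $f$ on $\fp[U\backslash G]$.

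Let $V\subseteq G$ be open and uniform. Over $\Omega(V)$ the module $M_f$ is the cokernel of an injective square matrix, so it is torsion. Its graded module for the $I_V$-adic filtration is generated in degree zero, hence is torsion too. By the theory of Hilbert polynomials, the \emph{multiplicity}
\[e_f(V)=\lim_{t\to\infty}\ (d-1)!\;t^{1-d}\dim M_f/I_V^tM_f\]
exists and is finite.

\begin{lem}\label{basic}\mbox{}
\begin{enumerate}
\item If $M$ is a finitely generated $\Omega(G)$-module and $U'\subseteq U$ are open subgroups, then $\dim M_{U'}\leq[U:U']\dim M_U$.
\item $e_f(G)=\ord f$ and $e_f(V^p)=p^{d-1}e_f(V)$.
\item $\kappa_f(V)\leq e_f(V)$. In particular, $\kappa_f(G_n)\leq(\ord f)\,[G:G_n]\,p^{-n}$.
\end{enumerate}
\end{lem}

\begin{proof}
(1) By Nakayama's lemma, $M$ is generated over $\Omega(U)$ by $\dim M_U$ elements.

(2) The module $\gr M_f$ is the quotient of $\gr\Omega(G)$ by the symbol of $f$, which gives the first claim. For the second, let $J=I_{V^p}\Omega(V)$. This is a two-sided ideal, and $J^tM_f=I_{V^p}^tM_f$. Since $g^p-1=(g-1)^p$, we have $J\subseteq I_V^p$. Also, a monomial $b^\alpha$ in generators of $V$ lies in $J^s$ for $s=\sum\lfloor\alpha_i/p\rfloor$. Hence $I_V^{pt+pd}\subseteq J^t\subseteq I_V^{pt}$, and the claim follows.

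(3) As $\Omega(V)$ is local, row and column operations reduce a square presentation of $M_f$ to a square presentation with entries in $I_V$. Its size is $\kappa=\kappa_f(V)$. The endomorphism it induces on $(\Omega(V)/I_V^t)^\kappa$ kills $(I_V^{t-1}/I_V^t)^\kappa$. Therefore
\[\dim M_f/I_V^tM_f\geq\kappa\binom{t+d-2}{d-1}.\]
Now let $t\to\infty$.
\end{proof}

\section{Localisation}

An Ore localisation reduces our problem to the numbers $\kappa_f(U)$. For uniform groups this step is standard, cf.\ \cite{harris,marshall}.

\begin{prop}\label{reduce}
Let $\G\subseteq PGL_2(\cO)$ be open and let $M$ be a finitely generated $\Omega(\G)$-module of rank $r$. There are non-zero $f_1,\dots,f_s\in\Omega(K_1)$ such that for every open $U\subseteq\G$,
\[\big|\dim M_U-r[\G:U]\big|\leq\sum_i\kappa_{f_i}(U\cap K_1).\]
Likewise, for a finitely generated $\Lambda(\G)$-module $M$ of rank $r$ there are $\tilde f_1,\dots,\tilde f_s\in\Lambda(K_1)\setminus p\Lambda(K_1)$ with
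\[\big|\rk_{\zp}M_U-r[\G:U]\big|\leq\sum_i\rk_{\zp}\big(\Lambda(K_1)/\Lambda(K_1)\tilde f_i\big)_{U\cap K_1}.\]
\end{prop}

\begin{proof}
Open subgroups of $PGL_2(\cO)$ have trivial centraliser, so $\G$ has no non-trivial finite normal subgroup. By \cite[Thm.~A]{ab2} this implies that $\Omega(\G)$ is a prime ring. Choose $m$ with $K_m\subseteq\G$. Since $\Omega(\G)$ is a crossed product of $\Omega(K_m)$ with a finite group, $S=\Omega(K_m)\setminus\{0\}$ is an Ore set of regular elements in $\Omega(\G)$. The localisation $Q$ is prime and of finite dimension over a skew field, so it is simple Artinian. Hence $Q\otimes M^t\cong Q^{tr}$ for some $t\geq1$ with $tr\in\mathbb Z$.

Clearing denominators, we find maps $\Omega(\G)^{tr}\to M^t$ and $M^t\to\Omega(\G)^{tr}$ with $S$-torsion cokernels. Let $C$ be the direct sum of these cokernels. Right exactness of coinvariants gives
\[t\,\big|\dim M_U-r[\G:U]\big|\leq\dim C_U\leq\dim C_{U\cap K_1}.\]
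Put $G'=\G\cap K_1$. Then $C$ is a quotient of a finite sum of modules $\Omega(G')/\Omega(G')f_i$ with $f_i\in S$. For $U'\subseteq G'$ open, $\fp[U'\backslash G']$ is a direct summand of the right $G'$-module $\fp[U'\backslash K_1]$. So the $U'$-coinvariants of the $i$th summand have dimension at most $\kappa_{f_i}(U')$.

The ring $\Lambda(\G)$ is prime as well, because its graded ring for the $p$-adic filtration is a polynomial ring over $\Omega(\G)$. The same proof therefore applies to it. Dividing $\tilde f_i$ by a power of $p$ does not affect $\zp$-ranks.
\end{proof}

\section{Evaluation at representations}

In this section $G$ is any uniform group of dimension $d$.

\subsection{The orbit method}
Let $\g^\vee$ be the group of continuous characters $\g\to\mu_{p^\infty}\subseteq\overline{\mathbb Q}_p^\times$, written additively. We use Kirillov's orbit method, which for compact $p$-adic groups goes back to Howe \cite{howe}. For $p$ odd it states the following \cite[Thm.~2.6]{bs}, \cite[Thm.~5.2]{gs}.

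\emph{The orbits $G\xi\subseteq\g^\vee$ are in bijection with the irreducible $\overline{\mathbb Q}_p$-representations $\rho_\xi$ of $G$ with open kernel, in such a way that}
\[\tr\rho_\xi(\exp x)=|G\xi|^{-1/2}\sum_{\xi'\in G\xi}\xi'(x)\qquad(x\in\g).\]

In particular $|G\xi|=(\dim\rho_\xi)^2$, and $\rho_\xi$ is trivial on $G_j$ exactly when $p^j\xi=0$. For a closed subgroup $Z\subseteq G$ put
\[w_Z(\xi)=\dim\rho_\xi^Z/\dim\rho_\xi .\]
Suppose that $Z=\exp\mathfrak z$, where $\mathfrak z$ is a $\zp$-submodule of $\g$ which is open or of rank one. Averaging the character formula over $\mathfrak z$ gives
\begin{equation}\label{proportion}
w_Z(\xi)=|G\xi\cap\mathfrak z^\perp|/|G\xi| .
\end{equation}
For $U$ open and $Z$ arbitrary, decomposing the permutation representation on $U\backslash G$ gives
\begin{equation}\label{double}
\sum_{\xi\in\g^\vee}w_U(\xi)\,w_Z(\xi)=\sum_\rho\dim\rho^U\dim\rho^Z=|U\backslash G/Z| .
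\end{equation}

\subsection{Lifts with small denominators}
An arbitrary lift of $f$ to characteristic zero may be nearly singular at some representations. The next lemma avoids this.

\begin{lem}\label{lift}
Let $\Delta$ be a group of order $p^a$. Every element of $\fp[\Delta]$ has a lift $\hat f\in\zp[\Delta]$ which is invertible in $\qp[\Delta]$ and satisfies $p^{2a+1}\hat f^{-1}\in\zp[\Delta]$.
\end{lem}

\begin{proof}
Let $\mathfrak M$ be a maximal order containing $\zp[\Delta]$. Then $p^a\mathfrak M\subseteq\zp[\Delta]$ by \cite[Prop.~27.1]{cr}. Moreover $\mathfrak M$ is a product of matrix rings over the valuation rings of division algebras, and over these every matrix has a Smith normal form \cite[\S17]{reiner}. So an arbitrary lift $f_0$ can be written as $f_0=uDu'$, where $u,u'\in\mathfrak M^\times$ and $D$ is diagonal in each factor.

Replace every diagonal entry of $D$ which is divisible by $p^{a+1}$, including zero, by $p^{a+1}$. Call the result $D'$ and put $\hat f=uD'u'$. Then $\hat f-f_0\in p^{a+1}\mathfrak M\subseteq p\zp[\Delta]$, so $\hat f$ is again a lift. Finally $p^{a+1}\hat f^{-1}\in\mathfrak M\subseteq p^{-a}\zp[\Delta]$.
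\end{proof}

\subsection{Weights}

\begin{defn}
Let $0\neq f\in\Omega(G)$, $N\geq1$ and $B>0$. An \emph{$(N,B)$-weight} for $f$ is a function $\varphi:\g^\vee[p^N]\to\mathbb R_{\geq0}$, invariant under $G\times\zp^\times$, such that
\[\Phi(U):=\sum_\xi\varphi(\xi)\,w_U(\xi)\leq B\,\kappa_f(U)\]
for all subgroups $U$ with $G_N\subseteq U\subseteq G$.
\end{defn}

If $U=\exp\mathfrak u$ for a lattice $\mathfrak u$, then \eqref{proportion} and the invariance of $\varphi$ give
\begin{equation}\label{annihilator}
\Phi(U)=\sum_{\xi\in\mathfrak u^\perp}\varphi(\xi).
\end{equation}

\begin{thm}\label{weights}
Let $0\neq f\in\Omega(G)$ and $N\geq1$.
\begin{enumerate}
\item There is an $(N,2dN+1)$-weight for $f$ such that, for all $U\supseteq G_N$,
\[\kappa_f(U)\leq\Phi(U)\leq(2dN+1)\,\kappa_f(U).\]
\item If $\tilde f\in\Lambda(G)$ lifts $f$, there is an $(N,1)$-weight for $f$ such that $\Phi(U)=\rk_{\zp}(\Lambda(G)/\Lambda(G)\tilde f)_U$ for all $U\supseteq G_N$.
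\end{enumerate}
\end{thm}

\begin{proof}
(1) Apply Lemma \ref{lift} to the image of $f$ in $\fp[G/G_N]$, with $a=dN$. With $v_p(p)=1$, put
\[\varphi(\xi)=v_p(\det\rho_\xi(\hat f))/\dim\rho_\xi .\]
This is finite, non-negative and $G$-invariant. An element of $\operatorname{Gal}(\overline{\mathbb Q}_p/\qp)$ with cyclotomic character $\lambda$ preserves $v_p$ and carries $\rho_\xi$ to $\rho_{\lambda\xi}$. Hence $\varphi$ is also $\zp^\times$-invariant.

Let $C$ be the cokernel of right multiplication by $\hat f$ on $\zp[U\backslash G]$. We have $\overline{\mathbb Q}_p[U\backslash G]=\bigoplus_\rho\rho^U\otimes\rho^*$, and $\hat f$ acts on $\rho^*$ by the transpose of $\rho(\hat f)$. So $C$ is finite and
\begin{equation}\label{product}
\operatorname{length}C=\sum_\rho\dim\rho^U\cdot v_p(\det\rho(\hat f))=\Phi(U).
\end{equation}
On the other hand $\dim C/pC=\kappa_f(U)$, and $C$ is killed by $p^{2dN+1}$. Both inequalities follow.

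(2) Put $\varphi(\xi)=\dim\ker\rho_\xi(\tilde f)/\dim\rho_\xi$. It is invariant for the same reason. The same decomposition identifies $\Phi(U)$ with the stated rank, and this rank is at most $\kappa_f(U)$.
\end{proof}

\begin{rem}
Formula \eqref{product} is a version at finite level of Venjakob's expression of Euler characteristics through the values of a characteristic element at Artin representations \cite{venjakob}. For abelian groups such sums of valuations were studied by Cuoco and Monsky \cite{cm}. Lemma \ref{lift} is what allows us to compare them with dimensions mod $p$ in both directions.
\end{rem}

\section{Diagonal congruence subgroups}

From now on $G=K_1$, so that $\g=p\,\Sl(\cO)$ and $G_j=K_{j+1}$. Write $\cO=\prod_\nu\cO_\nu$ with $\cO_\nu$ local of rank $n_\nu$ over $\zp$. Correspondingly $G=\prod G^{(\nu)}$ and $\g=\prod\g^{(\nu)}$.

Choose a character $\psi$ of $\cO_\nu[1/p]$ which is trivial on $\cO_\nu$ but on no larger fractional ideal. The trace form on $\Sl(\cO_\nu)$ is perfect. Hence the characters of $\g^{(\nu)}$ killed by $p^j$ are
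\begin{equation}\label{eta}
x\mapsto\psi\big(p^{-j-1}\tr(\eta x)\big),\qquad\eta=\mat abc{-a}\in\Sl(\cO_\nu/p^j).
\end{equation}
The group acts on $\eta$ by conjugation. For $j\geq1$ the character has order $p^j$ exactly when $\eta\not\equiv0\bmod p$.

\begin{lem}\label{diagonal}
Let $\eta\in\Sl(\cO_\nu/p^j)$ with $\eta\not\equiv0\bmod p$. Among the $G^{(\nu)}$-conjugates of $\eta$, those with $a=0$ have proportion at most $2p^{-n_\nu(j-2)}$.
\end{lem}

\begin{proof}
If $a=0$, then one of $b,c$ is not divisible by $p$. Conjugation by $\mat10y1$ with $y\in p\cO_\nu$ fixes $b$ and replaces $a$ by $a-by$. If $p\nmid b$, the equation $a-by=0$ determines $y$ modulo $p^{j-1}$. So it holds for a proportion at most $p^{-n_\nu(j-2)}$ of all $y\in p\cO_\nu$. This bounds the proportion of conjugates with $a=0$ and $p\nmid b$. The case $p\nmid c$ is symmetric.
\end{proof}

\begin{thm}\label{torus}
Let $\G\subseteq PGL_2(\cO)$ be open and let $M$ be a finitely generated $\Omega(\G)$-module. For all $n\geq1$ and all open subgroups $U\subseteq\G\cap TK_n$,
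\[\dim M_U=\rk(M)\,[\G:U]+O\big(n\,[\G:U]\,p^{-n}\big).\]
\end{thm}

\begin{proof}
Put $T_n=K_1\cap TK_n$. By Proposition \ref{reduce} and Lemma \ref{basic}(1), it suffices to show for $0\neq f\in\Omega(G)$ that
\[\kappa_f(T_n)\ll n\,[G:T_n]\,p^{-n}.\]
For $x\in\g$ we have $\exp x=c_0+c_1x$ with $c_0\in\cO$ and $c_1\in\cO^\times$. Hence $T_n=\exp\mathfrak u$, where $\mathfrak u$ consists of the $x\in\g$ whose off-diagonal entries are divisible by $p^n$. In particular $[G:T_n]=\prod_\nu p^{2n_\nu(n-1)}$.

Let $\varphi$ be the weight of Theorem \ref{weights}(1) with $N=n$. Sort the characters $\xi=(\xi_\nu)$ by the orders $p^{j_\nu}$ of their components. Only those with all $j_\nu\leq n-1$ contribute to $\Phi(T_n)$. An element of $\mathfrak u^\perp$ is trivial on diagonal matrices, so it has $a=0$ in every component. By \eqref{proportion} and Lemma \ref{diagonal},
\[w_{T_n}(\xi)\ll\prod_\nu p^{-n_\nu j_\nu}.\]
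By \eqref{annihilator}, the sum of $\varphi(\xi)$ over all $\xi$ with given orders is at most $\Phi(G_{\mathbf j})$, where $G_{\mathbf j}=\prod_\nu G^{(\nu)}_{j_\nu}$. This group lies in $G_{\min j_\nu}$, so Lemma \ref{basic}(1),(3) give
\[\Phi(G_{\mathbf j})\ll n\,\kappa_f(G_{\mathbf j})\ll n\,p^{-\min j_\nu}\prod_\nu p^{3n_\nu j_\nu}.\]
Multiply the last two estimates, write $j_\nu=n-1-i_\nu$, and sum. The result is
\[\kappa_f(T_n)\leq\Phi(T_n)\ll n\,[G:T_n]\,p^{-n}\sum_{(i_\nu)}p^{\max i_\nu-2\sum n_\nu i_\nu}.\]
The last sum is at most $\prod_\nu\sum_{i\geq0}p^{-i}$, which is bounded.
\end{proof}

\begin{rem}\label{sharp}
Let $M$ be a finitely generated $\Omega(G)$-module of codimension one, that is, a torsion module with $\operatorname{Ext}^1(M,\Omega(G))\neq0$. Its Gelfand--Kirillov dimension is $d-1$ by \cite[\S5.4]{ab1}. Hence
\[\dim M_{G_j}\geq\dim M/I_G^{p^j}M\gg p^{(d-1)j}.\]
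By Lemma \ref{basic}(1), $\dim M_U\gg[G:U]\,p^{-n}$ whenever $K_n\subseteq U\subseteq G$. For $U=T_n$ this matches Theorem \ref{torus} up to the factor $n$.
\end{rem}

\section{Multiplicities on the tree}

In this section and the next, $\cO=\zp$ and $0\neq f\in\Omega(G)$ is fixed.

A vertex $v$ of the Bruhat--Tits tree is the homothety class of a lattice $L\subseteq\qp^2$. Let $\mathfrak s_v=\mathfrak{sl}(L)$, and for $m\geq1$ let $K_{v,m}=\exp(p^m\mathfrak s_v)$. These groups are uniform, and $G=K_{v_0,1}$ for the standard vertex $v_0$. By Lemma \ref{basic}(2), the number
\[e(v)=p^{-2m}\,e_f(K_{v,m})\]
is the same for all $m$ with $K_{v,m}\subseteq G$.

\begin{thm}\label{super}
The function $e$ is superharmonic. That is, for every vertex $v$,
\[\sum_{v'\sim v}e(v')\leq(p+1)\,e(v),\]
where $v'$ runs over the $p+1$ neighbours of $v$.
\end{thm}

Before proving this we need a lemma on polynomials. For each neighbour $v'$ there is a basis of $L$ in which the matrices $E=\mat0100$, $H=\mat100{-1}$, $F=\mat0010$ span $\mathfrak s_v$, while $p^{-1}E,H,pF$ span $\mathfrak s_{v'}$. Thus
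\[R:=\operatorname{Sym}(\mathfrak s_v/p\mathfrak s_v)=\fp[E,H,F].\]
For a homogeneous $P\neq0$ in $R$, let $o_{v'}(P)$ be the minimum of $(p+1)\alpha_E+\alpha_H$ over the monomials $E^{\alpha_E}H^{\alpha_H}F^{\alpha_F}$ occurring in $P$. Clearly $o_{v'}(PP')=o_{v'}(P)+o_{v'}(P')$.

\begin{lem}\label{bezout}
$\sum_{v'\sim v}o_{v'}(P)\leq(p+1)\deg P$.
\end{lem}

\begin{proof}
The Casimir tensor $H\otimes H+2E\otimes F+2F\otimes E$ does not depend on the basis of $L$. The $p$th power map on $R$ is $\fp$-linear. Hence the polynomial
\[Q=H^{p+1}+2EF^p+2FE^p\]
is the same for all neighbours. Its partial derivatives $2F^p,H^p,2E^p$ have no common zero. So $Q=0$ is a smooth plane curve, and $Q$ is absolutely irreducible. Since $o_{v'}(Q)=p+1$, the lemma holds with equality for $P=Q$. By additivity we may assume that $Q\nmid P$.

Let $z_{v'}$ be the point $E=H=0$ of the curve. These $p+1$ points are distinct, because the planes spanned by $E$ and $H$ are the $p+1$ Borel subalgebras of $\mathfrak s_v/p\mathfrak s_v$. In the chart $F=1$ the curve is $H^{p+1}+2E+2E^p=0$. So on the curve $H$ vanishes to order $1$ at $z_{v'}$, and $E$ vanishes to order $p+1$. Consequently $P$ vanishes there to order at least $o_{v'}(P)$. By B\'ezout's theorem, $P$ has $(p+1)\deg P$ zeros on the curve, counted with multiplicity.
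\end{proof}

\begin{proof}[Proof of Theorem \ref{super}]
Choose $m\geq2$ with $V=K_{v,m}\subseteq G$. Identify $\gr\Omega(V)$ with $R$, so that $\exp(p^mx)-1$ has symbol $x$. Let $u_1,\dots,u_s$ be minimal generators of $M_f$ over $\Omega(V)$. Adjoining their symbols one at a time filters $\gr M_f$ with successive quotients $R/\mathfrak a_i$, where the $\mathfrak a_i$ are non-zero homogeneous ideals.

Write $\mathfrak a_i=P_i\mathfrak b_i$, where $P_i$ is the greatest common divisor of $\mathfrak a_i$. Then $R/\mathfrak b_i$ has Krull dimension at most one, so its graded pieces have bounded dimension. It follows that $P=\prod P_i$ has degree $D=e_f(V)$. Note that $P$ does not depend on a choice of neighbour.

Now fix a neighbour $v'$, with its basis $E,H,F$. The group $V'=K_{v',m+1}$ has Lie lattice spanned by $p^mE$, $p^{m+1}H$, $p^{m+2}F$. It lies in $V$ and contains $K_{v,m+2}\supseteq[V,V]$, so it is normal in $V$. Hence $J=I_{V'}\Omega(V)$ is a two-sided ideal, and $J^tM_f=I_{V'}^tM_f$. Put $b_x=\exp(p^mx)-1$. Then $b_E$, $b_H^p$ and $b_F^{p^2}$ lie in $J$. So the monomial $b^\beta=b_E^{\beta_E}b_H^{\beta_H}b_F^{\beta_F}$ lies in $J^{\ell(\beta)}$, where
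\[\ell(\beta)=\beta_E+\lfloor\beta_H/p\rfloor+\lfloor\beta_F/p^2\rfloor .\]

Choose a monomial order on $R$ for which the leading monomial of a homogeneous polynomial minimises $(p+1)\alpha_E+\alpha_H$. Let $\alpha(i)$ be the leading exponent of $P_i$. Then $\alpha=\sum\alpha(i)$ is the leading exponent of $P$. Let $B_i$ be the set of exponents which are not leading exponents of elements of $\mathfrak a_i$. The corresponding monomials form a basis of $R/\mathfrak a_i$. Therefore the elements $b^\beta u_i$ with $\beta\in B_i$ span $M_f$ topologically, and
\[\dim M_f/J^tM_f\leq\sum_i\#\{\beta\in B_i:\ell(\beta)<t\}.\]

We count these exponents. If $\beta\in B_i$ and $\beta\geq\alpha(i)$ componentwise, then $\beta-\alpha(i)$ is not a leading exponent of $\mathfrak b_i$. There are boundedly many such $\beta$ in each degree, hence $O(t)$ with $\ell(\beta)<t$. Every other $\beta$ satisfies
\[\beta_E<\alpha(i)_E,\qquad\beta_H<\alpha(i)_H\qquad\text{or}\qquad\beta_F<\alpha(i)_F .\]
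For a fixed value of $\beta_E$, of $\beta_H$ or of $\beta_F$, the number of $\beta$ with $\ell(\beta)<t$ is $p^3t^2/2$, $p^2t^2/2$ or $pt^2/2$ respectively, up to $O(t)$. Letting $t\to\infty$ and using $\alpha_E+\alpha_H+\alpha_F=D$, we obtain
\[e_f(V')\leq p^3\alpha_E+p^2\alpha_H+p\alpha_F=pD+p(p-1)\,o_{v'}(P).\]
Summing over $v'$ and applying Lemma \ref{bezout} gives
\[\sum_{v'\sim v}e_f(K_{v',m+1})\leq p^2(p+1)\,D .\]
Divide by $p^{2m+2}$.
\end{proof}

As a consequence, Harris's bound holds uniformly over the whole tree.

\begin{cor}\label{uniformharris}
If $K_{v,m}\subseteq G$, then $\kappa_f(K_{v,m})\leq(p+1)(\ord f)\,p^{2m-2}$.
\end{cor}

\begin{proof}
Let $a_s$ be the mean of $e$ on the sphere of radius $s$ about $v_0$. Theorem \ref{super} gives $a_1\leq a_0$, and $p(a_{s+1}-a_s)\leq a_s-a_{s-1}$ for $s\geq1$. By induction $a_s\leq a_0=p^{-2}\ord f$ for all $s$.

The function $e$ is non-negative. It is $G$-invariant, because $g\in G$ maps $I_V^tM_f$ onto $I_{gVg^{-1}}^tM_f$. For $s\geq1$ the sphere is $\mathbb P^1(\mathbb Z/p^s)$, which consists of $p+1$ orbits of $G$ of equal size. Hence $e(v)\leq(p+1)a_0$ for every $v$. Now apply Lemma \ref{basic}(3).
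\end{proof}

\section{Arbitrary open subgroups}

Let $\xi\in\g^\vee$ have order $p^j$ with $j\geq1$, and let $\eta\in\Sl(\mathbb Z/p^j)$ correspond to it as in \eqref{eta}. Let $s=s(\xi)$ be the largest integer with $2s\leq j$ and $p^{2s}\mid\det\eta$. By the \emph{class} of $\xi$ we mean its orbit under $G\times\zp^\times$. Both $j$ and $s$ are constant on a class.

\begin{prop}\label{pointwise}
With this notation the following hold.
\begin{enumerate}
\item If $\varphi$ is an $(N,B)$-weight for $f$ and $j\leq N$, then
\[\varphi(\xi)\leq(p+1)p^4\,B\,(\ord f)\,p^{s-j}.\]
\item There is an element $g\in K_1\setminus K_2$ such that $w_{\langle g\rangle}\geq p^{s-j}/(4p^2)$ on the class of $\xi$.
\item The characters of order $p^j$ fall into $O(j)$ classes.
\end{enumerate}
\end{prop}

\begin{proof}
Since $p$ is odd, $\eta$ is not scalar modulo $p$. So in a suitable basis of $\zp^2$ we have $\eta=\mat01{-\delta}0$, where $\delta\in\zp$ lifts $\det\eta$. We compute in this basis, which is harmless because $G$ is normal in $GL_2(\zp)$.

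Scalars and diagonal elements of $G$ carry $\eta$ to $\mat0bc0$, for any $b\in1+p\zp$ and any $c\in-\delta(1+p\zp)$. Conjugating further by $\mat10y1$, we see that the class of $\xi$ contains all the matrices
\begin{equation}\label{family}
\begin{pmatrix}-by&b\\c-by^2&by\end{pmatrix},\qquad b\in1+p\zp,\quad c\in-\delta(1+p\zp),\quad y\in p^{s+1}\zp .
\end{equation}
Modulo $p^j$ such a matrix determines $b$, $y$ and $c$. There are $p^{j-1}$ values of $b$ and $p^{j-s-1}$ values of $y$. Since $\min(v_p(\delta),j)\leq2s+1$, there are at least $p^{j-2s-2}$ values of $c$. So \eqref{family} gives at least $p^{3(j-s)-4}$ characters.

(1) Let $v$ be the vertex for which $\mathfrak s_v$ is spanned by $p^{-s}E,H,p^sF$, and put $m=j-s+1$. Then $G_j\subseteq K_{v,m}\subseteq G$. The annihilator of $p^m\mathfrak s_v$ consists of the matrices in $\Sl(\mathbb Z/p^j)$ whose diagonal is divisible by $p^s$ and whose lower left entry is divisible by $p^{2s}$. It contains the matrices \eqref{family}, on which $\varphi$ takes the constant value $\varphi(\xi)$. By \eqref{annihilator} and Corollary \ref{uniformharris},
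\[p^{3(j-s)-4}\,\varphi(\xi)\leq\Phi(K_{v,m})\leq B\,(p+1)(\ord f)\,p^{2(j-s)}.\]

(2) Put $x=p\mat01\delta0$ and $g=\exp x$. The condition $\xi'(x)=1$ is unaffected by scaling $\xi'$ by a unit. So by \eqref{proportion}, the function $w_{\langle g\rangle}$ is constant on the class, and its value is the proportion of the class satisfying this condition.

The matrix \eqref{family} satisfies the condition when $c=by^2-b\delta$. For all $b$ and $y$ this value of $c$ lies in $-\delta(1+p\zp)$ modulo $p^j$, because $v_p(y^2)\geq2s+2>\min(v_p(\delta),j)$. This gives $p^{2j-s-2}$ elements of the class.

On the other hand, every matrix $\mat abc{-a}$ in the class has a unit entry and satisfies $a^2+bc\equiv0\bmod p^{2s}$. If $b$ or $c$ is a unit, this congruence determines the other one modulo $p^{2s}$. If $a$ is a unit, it determines $a$ modulo $p^{2s}$ up to sign. So the class has at most $4p^{3j-2s}$ elements, and the claim follows.

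(3) By the normal form above, the orbit of $\eta$ under $GL_2(\zp)\times\zp^\times$ is determined by $\det\eta\in\mathbb Z/p^j$ up to squares of units. This leaves $2j+1$ possibilities. Each such orbit splits into at most $|PGL_2(\fp)|$ classes.
\end{proof}

For an open subgroup $U\subseteq PGL_2(\zp)$ put
\[\omega(U)=\max_{g\in K_1\setminus K_2}\big|(U\cap K_1)\backslash K_1/\langle g\rangle\big| .\]

\begin{thm}\label{all}
Let $\G\subseteq PGL_2(\zp)$ be open and let $M$ be a finitely generated $\Omega(\G)$-module. For every open subgroup $U\subseteq\G$ of level $p^n$,
\[\big|\dim M_U-\rk(M)\,[\G:U]\big|\ll n\cdot\min\big\{[\G:U]\,p^{-n/2},\ n^2\,\omega(U)\big\}.\]
If $M$ is a finitely generated $\Lambda(\G)$-module, then
\[\big|\rk_{\zp}M_U-\rk(M)\,[\G:U]\big|\ll\min\big\{[\G:U]\,p^{-n/2},\ n^2\,\omega(U)\big\}.\]
\end{thm}

\begin{proof}
The group $U\cap K_1$ also has level $p^n$. By Proposition \ref{reduce} and Theorem \ref{weights}, it therefore suffices to prove the following. If $U\subseteq G$ has level $p^n$ and $\varphi$ is an $(n,B)$-weight for $f$, then
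\[\Phi(U)\ll B\min\big\{[G:U]\,p^{-n/2},\ n^2\,\omega(U)\big\}.\]
Only characters of order $p^j$ with $j\leq n-1$ contribute to $\Phi(U)$. For the trivial character we have $\varphi(0)=\Phi(G)\leq B$.

Let $p^i=[G_j:G_j\cap U]$. The $p^i$th power of every element of $G_j$ lies in $U$. Hence $K_{j+i+1}=G_{j+i}\subseteq U$, and so $i\geq n-1-j$. Applying \eqref{double} with $Z=G_j$, we get
\[\sum_{p^j\xi=0}w_U(\xi)=[G:UG_j]\leq[G:U]\,p^{j+1-n}.\]
Since $s\leq j/2$, Proposition \ref{pointwise}(1) gives $\varphi(\xi)\ll Bp^{-j/2}$ for $\xi$ of order $p^j$. Therefore
\[\Phi(U)\ll B\,[G:U]\sum_{j=0}^{n-1}p^{j/2-n}\ll B\,[G:U]\,p^{-n/2}.\]

For the second bound, let $\mathcal C\neq\{0\}$ be a class and take $g$ as in Proposition \ref{pointwise}(2). Then $\varphi\ll B\,w_{\langle g\rangle}$ on $\mathcal C$. By \eqref{double},
\[\sum_{\xi\in\mathcal C}\varphi(\xi)\,w_U(\xi)\ll B\,|U\backslash G/\langle g\rangle|\leq B\,\omega(U).\]
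By Proposition \ref{pointwise}(3), only $O(n^2)$ classes contribute.
\end{proof}

\begin{ex}\label{cusps}
For $g\in K_1\setminus K_2$ the element $f=g-1$ has $\ord f=1$, and $\kappa_f(U)=|U\backslash K_1/\langle g\rangle|$. The estimates above are linear in $\ord f$. So for every $U\subseteq K_1$ of level $p^n$,
\[\omega(U)\leq\sup_{0\neq f\in I_G}\frac{\kappa_f(U)}{\ord f}\ll n^3\,\omega(U).\]

An upper unipotent matrix fixes the $p^{\lfloor n/2\rfloor}$ points $[1:y]\in\mathbb P^1(\mathbb Z/p^n)$ with $y^2=0$. Take $g=\mat1p01$, and let $U$ be the stabiliser of $[1:0]$ in $K_1$. Then $U$ has level $p^n$ and index $p^{n-1}$, while $|U\backslash K_1/\langle g\rangle|\geq p^{\lfloor n/2\rfloor}$. Hence the exponent $1/2$ cannot be improved, over $\fp$ or over $\zp$.
\end{ex}

\section{Homology of coverings}

Let $\G\subseteq PGL_2(\cO)$ be open. Let $C_\bullet$ be a complex of free $\Omega(\G)$-modules of finite ranks $c_i$, and put $M_i=\operatorname{coker}(C_{i+1}\to C_i)$. Then
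\[\dim H_i((C_\bullet)_U)=\dim(M_i)_U+\dim(M_{i-1})_U-c_{i-1}[\G:U].\]
Since the rank is additive, it follows that
\begin{equation}\label{complex}
\dim H_i((C_\bullet)_U)=\rk H_i(C_\bullet)\cdot[\G:U]+\text{error},
\end{equation}
where the error is bounded as in Theorem \ref{torus} or Theorem \ref{all}, whichever applies. The same argument works for $\zp$-ranks over $\Lambda(\G)$.

For a free resolution of $M$, this shows that $\dim H_i(U,M)$ is bounded by the error term for every $i\geq1$. For the chain complex of a covering with group dense in $\G$, it gives Betti numbers.

\subsection{Hyperbolic $3$-manifolds}
Let $Y$ be an orientable hyperbolic $3$-manifold of finite volume. After conjugation, $\pi_1(Y)\subseteq PGL_2(k)$ for a number field $k$. Let $\mathfrak p$ be a prime of $k$ above an odd prime $p$ such that $k_{\mathfrak p}=\qp$ and $\pi_1(Y)\subseteq PGL_2(\zp)$. There are infinitely many such primes.

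The closure $\G$ of $\pi_1(Y)$ is open, because $\pi_1(Y)$ is not virtually soluble whereas all proper subalgebras of $\Sl(\qp)$ are soluble. Let $Y_0(p^n)$ be the covering which corresponds to the matrices that are upper triangular modulo $p^n$.

\begin{cor}\label{hyp}
We have $b_1(Y_0(p^n);\mathbb Q)\ll p^{n/2}$. If $Y$ has a cusp and $\G$ is transitive on $\mathbb P^1(\zp)$, then also $b_1(Y_0(p^n);\mathbb Q)\geq p^{\lfloor n/2\rfloor}$.
\end{cor}

By strong approximation, transitivity holds for all but finitely many $\mathfrak p$.

\begin{proof}
The manifold $Y$ is homotopy equivalent to a finite complex. Apply \eqref{complex} over $\Lambda(\G)$, first with $U=K_n$ for large $n$. By L\"uck's approximation theorem, the coefficient of the main term is the first $L^2$-Betti number of $Y$, and this number is zero \cite[Thms.~13.3 and 4.1]{lueck}.

For large $n$, the subgroup defining $Y_0(p^n)$ has level $p^n$ and index at most $2p^n$. So Theorem \ref{all} gives the upper bound.

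In the transitive case, the cusps of $Y_0(p^n)$ above a given cusp of $Y$ correspond to the orbits of a unipotent subgroup on $\mathbb P^1(\mathbb Z/p^n)$. By Example \ref{cusps} there are at least $p^{\lfloor n/2\rfloor}$ of them. The first Betti number of an orientable hyperbolic $3$-manifold is at least its number of cusps.
\end{proof}

\subsection{Arithmetic groups}
Let $k$ be a number field and $\mathfrak n$ a non-zero ideal of its ring of integers $\cO_k$, prime to $p$. Let $\Gamma\subseteq SL_2(\cO_k)$ be the principal congruence subgroup of level $\mathfrak np$. It is torsion-free and has a finite classifying complex. By strong approximation its closure is $K_1$, for $\cO=\cO_k\otimes\zp$.

Let $\Gamma_0(p^n)\subseteq\Gamma$ consist of the matrices whose lower left entry is divisible by $p^n$. Its index is $V_n=p^{(n-1)[k:\mathbb Q]}$.

\begin{cor}\label{bianchi}
For every $i$ there is an integer $\beta_i\geq0$ such that
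\[b_i(\Gamma_0(p^n);\fp)=\beta_iV_n+O\big(n\,V_n\,p^{-n/2}\big).\]
If $k$ is imaginary quadratic, then moreover $b_1(\Gamma_0(p^n);\fp)\gg V_n^{3/4}$.
\end{cor}

\begin{proof}
Let $C_\bullet$ be the chain complex of the classifying complex with coefficients in $\Omega(G)$, where $G=K_1$, and put $\beta_i=\rk H_i(C_\bullet)$.

As in \cite{marshall}, we conjugate by $\mat{p^m}001$, where $m=\lfloor(n-1)/2\rfloor$. This carries $\Gamma_0(p^n)$ onto $\Gamma\cap U$, where $U\subseteq K_1$ is defined by requiring the upper right entry to be divisible by $p^{m+1}$ and the lower left entry by $p^{n-m}$. The group $U$ is uniform, has index $V_n$, and satisfies $K_{n-m}\subseteq U\subseteq TK_{m+1}$. The first claim now follows from \eqref{complex} and Theorem \ref{torus}.

For the lower bound we argue as in \cite{ce2}. We may assume that $\beta_1=0$. The classifying complex can be taken to be two-dimensional, and its Euler characteristic is zero. As $\beta_0=0$, also $\beta_2=0$, so $C_2\to C_1$ is injective.

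The torsion module $M=H_1(C_\bullet)$ is non-zero, since otherwise $\fp$ would have projective dimension at most $2$ over $\Omega(G)$ instead of $6$. The inclusion $M\to C_1/C_2$ does not lift to the torsion-free module $C_1$. Hence $\operatorname{Ext}^1(M,C_2)\neq0$, and $M$ has codimension one. By Remark \ref{sharp},
\[\dim M_U\gg V_n\,p^{-(n-m)}\gg V_n^{3/4}.\]
Finally, the hyperhomology spectral sequence gives an exact sequence
\[H_2(U,\fp)\to M_U\to H_1(\Gamma\cap U,\fp)\to H_1(U,\fp)\to0.\]
Since $U$ is uniform of dimension $6$, its outer terms have dimensions $15$ and $6$. The lower bound follows.
\end{proof}

\end{document}
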